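\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathrsfs}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\llbracket}{[\negthinspace[}
\newcommand{\rrbracket}{]\negthinspace]}
\newcommand{\llpar}{(\negthinspace(}
\newcommand{\rrpar}{)\negthinspace)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Sk}{\mathrm{Sk}}
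\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\divi}{\mathrm{div}}
\DeclareMathOperator{\rk}{rk}

\newcommand{\sss}{\par\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\begin{document}
\title[The Betti numbers of the essential skeleton]{The Betti numbers of the essential skeleton of a Calabi-Yau variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic zero and let $X$ be a Calabi-Yau variety over $k\llpar t\rrpar$. We prove that the Betti numbers of the essential skeleton of $X$, with coefficients in any field, are bounded in terms of the dimension of $X$ only. Thus the integral homology of the Berkovich analytification of $X$, torsion included, has a uniformly bounded number of generators. This is an analog of Gromov's Betti number theorem for manifolds of non-negative curvature. In the proof, comparison geometry is replaced by a count of sections of an ample line bundle, and the gradient flow is replaced by the Minimal Model Program.
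\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Throughout this paper, $k$ is an algebraically closed field of characteristic zero, $R=k\llbracket t\rrbracket$ and $K=k\llpar t\rrpar$. By a Calabi-Yau variety over $K$ we mean a smooth, projective and geometrically connected $K$-variety $X$ whose canonical divisor is torsion. Its Berkovich analytification $X^{\an}$ contains a canonical compact polyhedron $\Sk(X)$, the {\em essential skeleton} \cite{KoSo,MuNi}. Nicaise and Xu identified $\Sk(X)$ with the dual complex of a minimal $dlt$-model and proved that $X^{\an}$ deformation retracts onto it \cite{NX,KNX}. So $X^{\an}$, $\Sk(X)$ and the dual complex of any projective $snc$-model of $X$ all have the same homotopy type.

Mirror symmetry suggests that very few homotopy types arise in this way. For instance, let $X$ be a semi-stable maximal degeneration of simply connected $n$-dimensional varieties with $h^{i,0}=0$ for $0<i<n$. Then $\Sk(X)$ should be the base of an SYZ fibration, and Kontsevich and Soibelman predict that it is an $n$-sphere. By \cite{NX}, it is a closed pseudo-manifold with the rational homology of a sphere. Koll\'ar and Xu confirmed the prediction for $n\leq 3$, and for $n=4$ when there is a minimal model that is $snc$ \cite{KX}.

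In higher dimensions, one of the main difficulties is torsion. The rational cohomology of $X^{\an}$ is the weight zero part of a limit mixed Hodge structure \cite{berk-limit}, so that its $i$-th rational Betti number is at most $h^{i,0}(X)\leq \binom{n}{i}$. But Hodge theory does not see homology with finite coefficients, and the difference can be large. For example, the dual complex of a rational singularity is $\Q$-acyclic, and every $\Q$-acyclic finite complex occurs; see \cite[\S1]{dFKX} and the references there. The recent bounds of Kai Xu for the Betti numbers of Calabi-Yau varieties of dimension at most four \cite{KaiXu} also concern rational coefficients. We are not aware of any result in the literature that limits, in arbitrary dimension, the amount of torsion in the homology of $\Sk(X)$.

Our main result, Theorem \ref{thm-main}, gives such a limit. For every $n$ there is a constant $c(n)$ such that
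$$\sum_{i\geq 0}\dim_{\F} H_i(\Sk(X),\F)\leq c(n)$$
for every $n$-dimensional Calabi-Yau variety $X$ over $K$ and every field $\F$. We do not fix a deformation type or the degree of a polarization, and the degeneration need not be maximal or semi-stable. The same bound, multiplied by the rank, holds for local systems. It follows that $H_*(X^{\an},\Z)$ is generated by $c(n)$ elements, and that $X^{\an}$ has the homotopy type of a complex with a bounded number of cells whenever it is simply connected (Corollary \ref{cor-cells}). This excludes rational homology spheres that have all the properties established in \cite{NX}; see \eqref{sss:Wu}. It does not settle the conjecture of Kontsevich and Soibelman: we bound the number of generators of the torsion, but not its order.

The model for our theorem is Gromov's bound for the Betti numbers of a closed Riemannian manifold of non-negative sectional curvature \cite{Gromov}. His proof has three geometric ingredients. Volume comparison shows that a ball is covered by a bounded number of smaller balls. Toponogov's theorem shows that the distance to a point has critical points, in the sense of Grove and Shiohama \cite{GrSh}, at a bounded number of scales only. At the remaining scales, a gradient-like flow compresses a ball into a much smaller one. These tools are not available on $\Sk(X)$, which is only a polyhedron, and we replace each of them by a statement in algebraic geometry.

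An ample line bundle $L$ on $X$ defines a distance on $\Sk(X)$. The substitute for both comparison theorems is an elementary packing lemma (Lemma \ref{lemm:pack}), which rests on the fact that $h^0(X,L^m)$ grows like $m^n$. We combine it with the valuatively independent bases of Blum and Liu \cite{BL}, which were used by Yang Li to do convex analysis on the skeleton in his work on the metric SYZ conjecture \cite{Li}. This yields a covering estimate (Proposition \ref{prop-cover}) and a bound on the number of critical scales (Proposition \ref{prop-crit}). The substitute for the flow is obtained by running the Minimal Model Program twice: once to compute the envelope of two semipositive metrics on $L$, and once to collapse a part of the skeleton by the method of de Fernex, Koll\'ar and Xu \cite{dFKX}. This is done in Section \ref{sec:models} and leads to Proposition \ref{prop-compress}. In Section \ref{sec:homology}, we deduce the theorem by Gromov's induction. As in \cite{NX}, we first treat families over an algebraic curve and then pass to $K$ by approximation.

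\subsection*{Terminology and conventions}
For the singularities of pairs and the Minimal Model Program (MMP), we use the language of \cite{KM,Kol13}; for dual complexes and collapses, that of \cite{dFKX}. The absolute value on $K$ is normalized by $|t|=1/e$, and for a point $x$ of a $K$-analytic space we write $v_x(f)=-\ln|f(x)|$. Homology means singular homology, and $H_*$ denotes the direct sum of the homology groups in all degrees.

\section{Crepant models}\label{sec:models}

\subsection{Models and the essential skeleton}
\sss \label{sss:setup} Let $\cC$ be a smooth connected affine $k$-curve with trivial canonical sheaf, let $0$ be a closed point of $\cC$, and let $t$ be a regular function on $\cC$ whose divisor is this point. We identify the completed local ring of $\cC$ at $0$ with $R$, and we set $C=\cC\setminus\{0\}$. Until the end of Section \ref{ss:bound}, we denote by $X$ a smooth projective $C$-scheme with connected fibers of dimension $n\geq 1$ such that $K_X\sim_{\Q}0$. We write
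$$S=\Sk(X_K).$$

\sss A {\em model} of $X$ is a normal, flat and projective $\cC$-scheme $\cZ$ together with an isomorphism $\cZ\times_{\cC}C\cong X$. If $\cZ_0=\sum_i N_iD_i$ is its fiber over $0$, then the valuation $N_i^{-1}\ord_{D_i}$ defines a point $x_i$ of $X_K^{\an}$. We call these points the {\em vertices} of $\cZ$. We say that $\cZ$ is {\em crepant} if it is $\Q$-factorial and all its vertices belong to $S$.

\sss \label{sss:NX} By \cite[2.3.6 and 3.3.3]{NX}, the family $X$ has a $\Q$-factorial model $\cX$ such that $(\cX,(\cX_0)_{\red})$ is $dlt$ and $K_{\cX}+(\cX_0)_{\red}\sim_{\Q}0$, and for every such model, $S$ is the dual complex of $(\cX_0)_{\red}$, embedded in $X_K^{\an}$ as a space of monomial valuations. Moreover, $S$ is a strong deformation retract of $X_K^{\an}$ \cite[3.3.5]{NX}. In particular, $S$ is a compact connected polyhedron of dimension at most $n$. We fix one such model $\cX$.

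Choose $m>0$ and a rational $m$-canonical form $\omega$ on $\cX$ with divisor $-m(\cX_0)_{\red}$. The log discrepancy of a prime divisor $D$ over $(\cX,(\cX_0)_{\red})$ is $1+\ord_D(\omega)/m$, and it vanishes precisely when $D$ corresponds to a rational point of $S$. Thus on every crepant model $\cZ$, the divisor of $\omega$ is $-m(\cZ_0)_{\red}$. It follows that $(\cZ,(\cZ_0)_{\red})$ is log canonical and has the same log discrepancies as $(\cX,(\cX_0)_{\red})$. For small rational $\varepsilon>0$, the divisor
\begin{equation}\label{eq:klt}
\Delta_{\cZ,\varepsilon}=(\cZ_0)_{\red}-\varepsilon \cZ_0
\end{equation}
is effective, the pair $(\cZ,\Delta_{\cZ,\varepsilon})$ is $klt$, and $K_{\cZ}+\Delta_{\cZ,\varepsilon}\sim_{\Q}0$.

\subsection{Collapsing a part of the skeleton}
\sss \label{sss:dFKX} We will use the following result from \cite[Lemma 16 and Corollary 22]{dFKX}. Let $(\cY,\Theta)$ be a $dlt$-pair, let $\pi:\cY\to \cZ$ be a projective morphism, and let $(\cY',\Theta')$ be obtained by running a $(K_{\cY}+\Theta)$-MMP over $\cZ$. Then the dual complex $\D(\lfloor\Theta'\rfloor)$ is the subcomplex of $\D(\lfloor\Theta\rfloor)$ formed by the strata at whose generic point $\cY\dashrightarrow \cY'$ is an isomorphism. If $\lfloor\Theta\rfloor$ is the support of an effective divisor that is numerically trivial over $\cZ$, then $\D(\lfloor\Theta\rfloor)$ collapses to this subcomplex. Our first proposition is a variant of \cite[Theorem 3]{dFKX}.

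\begin{prop}\label{prop-tube}
Let $\cZ$ be a crepant model of $X$. Write $\cZ_0=Z'+Z''$, where $Z'$ and $Z''$ are effective divisors without common components, and consider the function
$$\ell:S\to[0,1]:z\mapsto v_z(Z'').$$
Then the inclusion $\{\ell=0\}\to\{\ell<1\}$ is a homotopy equivalence.
\end{prop}
\begin{proof}
We can assume that $Z'$ and $Z''$ are non-zero. Let $\pi:\cY\to\cZ$ be a projective $\Q$-factorial $dlt$-modification of $(\cZ,(\cZ_0)_{\red})$ \cite[\S1.4]{Kol13}. Its exceptional divisors have log discrepancy zero, so they lie over $0$. Since $X$ is smooth, $\pi$ is an isomorphism over $C$. Thus $\cY$ is a model as in \eqref{sss:NX}, and $S$ is the dual complex of $(\cY_0)_{\red}$.

Write $\cY_0=\sum_i N_iD_i$ and let $\ell_i$ be the value of $\ell$ at the vertex associated with $D_i$. Then
$$\pi^*Z''=\sum_i \ell_iN_iD_i,\qquad \pi^*Z'=\sum_i(1-\ell_i)N_iD_i,$$
and $\ell$ is affine on each face of the dual complex. Hence $\{\ell=0\}$ is the union of the faces all of whose vertices satisfy $\ell_i=0$. Similarly, $\{\ell<1\}$ deformation retracts onto the union $S'$ of the faces all of whose vertices satisfy $\ell_i<1$. It suffices to show that $S'$ collapses to $\{\ell=0\}$.

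For small rational $\varepsilon>0$, we set
$$\Theta=(\cY_0)_{\red}-\varepsilon\sum_{\ell_i=1}N_iD_i,\qquad E=\sum_{0<\ell_i<1}\ell_iN_iD_i.$$
The pair $(\cY,\Theta)$ is $dlt$, the divisor $\lfloor\Theta\rfloor$ is the support of $\pi^*Z'$, and its dual complex is $S'$. The divisor $E$ is effective and $\pi$-exceptional, and
$$K_{\cY}+\Theta\sim_{\Q}\varepsilon E-\varepsilon\pi^*Z''.$$
Subtracting a small multiple of $\pi^*Z'$ from $\Theta$, we get a $klt$-pair whose log canonical divisor has the same numerical class over $\cZ$. So by \cite[1.4.2]{BCHM}, there is a $(K_{\cY}+\Theta)$-MMP over $\cZ$ that ends with a minimal model $(\cY',\Theta')$. The strict transform of $E$ on $\cY'$ is effective, exceptional and nef over $\cZ$. Thus it is zero, by the negativity lemma \cite[3.39]{KM}. Therefore $\D(\lfloor\Theta'\rfloor)$ has no vertex with $\ell_i>0$. On the other hand, the exceptional locus of each step of the MMP is contained in the strict transform of $E$, so that every stratum that is not contained in the support of $E$ survives. We conclude that $\D(\lfloor\Theta'\rfloor)=\{\ell=0\}$, and the result follows from \eqref{sss:dFKX}.
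\end{proof}

\subsection{Sections and envelopes}
\sss \label{sss:trop} We fix a very ample line bundle $\cL$ on $\cX$ and a global section $\sigma$ of $\cL$ whose divisor contains no stratum of $(\cX_0)_{\red}$. We denote by $L$ the restriction of $\cL$ to $X$ and we set $A_m=H^0(X_K,L^m)$. For $m>0$ and a non-zero $s$ in $A_m$, we define
$$\tau_s:S\to\R:x\mapsto \frac{1}{m}\ln\left|\frac{s}{\sigma^m}(x)\right|.$$
Let $\cT$ be the set of all these functions. By taking products of sections and multiplying by powers of $t$, one sees that $\cT$ is stable under convex combinations with rational coefficients and under addition of rational constants. Every element of $\cT$ is represented in every sufficiently divisible degree $m$. It is even represented by an element of $H^0(X,L^m)$, because this subset is dense in $A_m$ and $\tau_s=\tau_{s'}$ whenever $|s-s'|<|s|$ on the compact set $S$. A {\em Fubini-Study function} on $S$ is the maximum of finitely many elements of $\cT$.

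\sss \label{sss:equi} By the definition of a monomial valuation, each $\tau\in\cT$ is convex and piecewise affine, with rational coefficients, on every face of the dual complex of $\cX$. Moreover, there is a Lipschitz constant on these faces that is valid for all $\tau\in\cT$. This is the uniform Lipschitz estimate of Boucksom, Favre and Jonsson \cite[Theorem 6.1]{BFJ}, applied to an $snc$-model that dominates $\cX$; see also \cite[\S2.3]{Li}. In particular, the family $\cT$ is equicontinuous and its members have uniformly bounded oscillation.

\sss The minimum of two Fubini-Study functions is usually not a Fubini-Study function. The function $u$ in the next proposition is its envelope. The point of the statement is that the region where the first function is the smaller one can be deformed into the locus where it touches the envelope, and that we can control where this deformation takes place.

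\begin{prop}\label{prop-env}
Let $\varphi$ and $\psi$ be Fubini-Study functions on $S$. Then there exist a Fubini-Study function $u\leq\min\{\varphi,\psi\}$ and subsets $P\subset U$ of $S$ with the following properties.
\begin{enumerate}
\item \label{it:he} The inclusion $P\to U$ is a homotopy equivalence.
\item \label{it:contact} We have $u=\varphi$ on $P$.
\item \label{it:in} The set $U$ contains every point $z$ such that $\varphi(z)<\psi(z)$.
\item \label{it:out} If $\xi$ is a Fubini-Study function such that $\xi<\varphi$ and $\xi\leq\psi$ at every point of $S$, then $\xi<\psi$ at every point of $U$.
\end{enumerate}
\end{prop}
\begin{proof}
Set $g=\min\{\varphi,\psi\}$. We choose a rational polyhedral subdivision of the dual complex of $\cX$ such that $g$ is affine on every cell, and we denote by $V$ its set of vertices. For small $\varepsilon$, the divisors associated with the points of $V$ have log discrepancy at most one with respect to the $klt$-pair $(\cX,\Delta_{\cX,\varepsilon})$. So by \cite[1.4.3]{BCHM}, there is a crepant model $\cY$ whose set of vertices is $V$. Write $\cY_0=\sum_iN_iD_i$, with vertices $x_i$. Let $H$ be the closure in $\cY$ of the divisor of $\sigma$ on $X$, and set
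$$G=H+\sum_iN_i\,g(x_i)D_i.$$
Let $m$ be sufficiently divisible and let $s$ be a non-zero element of $H^0(X,L^m)$. Then $s/\sigma^m$ belongs to $H^0(\cY,mG)$ if and only if $\tau_s\leq g$ on $V$. By the convexity of $\tau_s$, this is equivalent to $\tau_s\leq g$ on $S$.

The divisor $G$ is ample over $C$, hence big over $\cC$. If $G'$ is an effective divisor that is $\Q$-linearly equivalent to a small positive multiple of $G$, then $(\cY,\Delta_{\cY,\varepsilon}+G')$ is $klt$ and its log canonical divisor is $\Q$-linearly equivalent to $G'$. By \cite[1.4.2]{BCHM} and the basepoint-free theorem, there is a $G$-MMP over $\cC$ that ends with a $\Q$-factorial variety $\cZ$ on which the strict transform $G_{\cZ}$ of $G$ is semi-ample. All its steps are isomorphisms over $C$, and they extract no divisors. Thus $\cZ$ is a crepant model.

Choose $m$ sufficiently divisible, so that $mG_{\cZ}$ is Cartier and generated by global sections $s_1/\sigma^m,\ldots,s_p/\sigma^m$. We define $u=\max_j\tau_{s_j}$. Since $H^0(\cZ,mG_{\cZ})=H^0(\cY,mG)$, we have $u\leq g$. We write $\cZ_0=Z'+Z''$, where $Z'$ consists of the components with $\varphi(x_i)\leq\psi(x_i)$ and $Z''$ of the other ones. With $\ell$ as in Proposition \ref{prop-tube}, we set
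$$P=\{\ell=0\},\qquad U=\{\ell<1\}.$$
Then \eqref{it:he} holds by that proposition.

Let $\xi$ be any Fubini-Study function. Let $a'$ and $a''$ be rational numbers such that $\xi-g\leq a'$ at the vertices of $Z'$ and $\xi-g\leq a''$ at the vertices of $Z''$. We claim that
\begin{equation}\label{eq:max}
\xi-u\leq a'(1-\ell)+a''\ell\quad\mbox{on }S.
\end{equation}
We can assume that $\xi=\tau_s$ with $s\in H^0(X,L^m)$, after replacing $m$ by a multiple and the $s_j$ by their powers. Let $z$ be a point of $S$, let $\zeta$ be its center on $\cZ$, and choose $j$ such that $s_j/\sigma^m$ generates $mG_{\cZ}$ at $\zeta$. Then $u(z)=\tau_{s_j}(z)$, and $\tau_{s_j}(x_i)=g(x_i)$ for every component $D_i$ of $\cZ_0$ that contains $\zeta$. Locally at $\zeta$, the function $s/s_j$ has no poles outside $\cZ_0$, and its order along $D_i$ is $-mN_i(\xi-g)(x_i)$. Thus the $\Q$-Cartier divisor
$$\divi(s/s_j)+m(a'Z'+a''Z'')$$
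is effective at $\zeta$. Applying $v_z$, we obtain \eqref{eq:max} at $z$.

For $\xi=\varphi$ we can take $a'=0$. Then \eqref{eq:max} gives $\varphi\leq u$ on $P$, which proves \eqref{it:contact}. For $\xi=\psi$ we can take $a''=0$. Then $\psi\leq u\leq\varphi$ outside $U$, which proves \eqref{it:in}. Finally, for $\xi$ as in \eqref{it:out}, we can take $a'<0$ and $a''=0$, so that $\xi<u\leq\psi$ on $U$.
\end{proof}

\section{The essential skeleton as a metric space}

\subsection{A packing lemma}
\sss \label{sss:dist} For points $x$ and $z$ of $S$, we set
$$\beta(x,z)=\sup_{\tau\in\cT}\,(\tau(z)-\tau(x)),\qquad d(x,z)=\beta(x,z)+\beta(z,x).$$
Thus all the increments $\tau(z)-\tau(x)$ lie in the interval
$$I(x,z)=[-\beta(z,x),\beta(x,z)],$$
and $d(x,z)$ is the length of this interval. By \eqref{sss:equi}, the functions $\beta$ and $d$ are finite and continuous. Clearly, $d$ is symmetric and satisfies the triangle inequality. If $d(x,z)=0$, then every $\tau\in\cT$ has the same increment as $\tau_\sigma=0$, so that the valuations $v_x$ and $v_z$ coincide. Hence $d$ is a distance, and since $S$ is compact, it induces the topology of $S$. Distances of this kind between valuations are studied in \cite{BoJo}. We denote by $B(x,r)$ the open ball in $S$ with center $x$ and radius $r$.

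\sss The following lemma will be the source of both of our counting estimates. It is a version for sections of the argument by which Danzer and Gr\"unbaum bounded the size of an antipodal set \cite{DG}: a convex body in $\R^n$ has room for at most $\lambda^{-n}$ non-overlapping copies of itself scaled by $\lambda$.

\begin{lemma}\label{lemm:pack}
Let $z_1,\ldots,z_q$ be distinct points of $S$, let $\Phi$ be a real function on $\{z_1,\ldots,z_q\}$, and let $\lambda$ be a rational number with $0<\lambda<1$. Assume that there are functions $\tau_1,\ldots,\tau_q$ in $\cT$ such that
$$(\tau_i-\Phi)(z_i)-(\tau_i-\Phi)(z_j)>\lambda\, d(z_i,z_j)$$
for all $i\neq j$. Then $q\leq\lambda^{-n}$.
\end{lemma}
\begin{proof}
For sufficiently divisible $m$, we represent $\tau_i$ by a section $s_i\in A_{(1-\lambda)m}$ and we consider the subspace $V_i=s_i\cdot A_{\lambda m}$ of $A_m$. If $f$ is a non-zero element of $V_i$, then $\tau_f=\tau_i+\lambda(\tau-\tau_i)$ for some $\tau\in\cT$. The values of $\tau-\tau_i$ at $z_i$ and $z_j$ differ by at most $d(z_i,z_j)$. Thus $\tau_f-\Phi$ has a strict maximum at $z_i$.

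We claim that the sum of the spaces $V_i$ is direct. Consider non-zero elements $f_j\in V_j$, where $j$ runs through a non-empty set $J$ of indices. Choose $i\in J$ such that $(\tau_{f_i}-\Phi)(z_i)$ is maximal. For every $j\neq i$ in $J$, we have
$$(\tau_{f_j}-\Phi)(z_i)<(\tau_{f_j}-\Phi)(z_j)\leq(\tau_{f_i}-\Phi)(z_i),$$
which means that $|(f_j/f_i)(z_i)|<1$. By the ultrametric inequality, $\sum_{j\in J}f_j\neq 0$. This proves the claim. It follows that $q\dim A_{\lambda m}\leq\dim A_m$, and we conclude by letting $m$ tend to infinity.
\end{proof}

\subsection{Covering a ball by smaller balls}
\sss \label{sss:BL} To construct functions $\tau_i$ as in Lemma \ref{lemm:pack}, we use the theorem of Blum and Liu on valuative independence \cite[Theorem 1.3]{BL}. It states that, for every sufficiently divisible $m$, the $K$-vector space $A_m$ has a basis $\theta_1,\ldots,\theta_p$ such that
$$\Big|\sum_{i=1}^p a_i\frac{\theta_i}{\sigma^m}(x)\Big|=\max_i\,\Big|a_i\frac{\theta_i}{\sigma^m}(x)\Big|$$
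for all $a_1,\ldots,a_p$ in $K$ and all $x$ in $S$.

\begin{lemma}\label{lemm:spread}
Let $T$ be a finite subset of $S$. Then there is a finite non-empty family of elements $\tau$ of $\cT$ with the following property. If $\E$ denotes the average over this family, then for all $x$ and $z$ in $T$ and every $a\in\R$,
\begin{align}
\beta(x,z)-\E[\tau(z)-\tau(x)]&\geq \frac{d(x,z)}{2\cdot 5^n},\label{eq:mean}\\
\E[(\tau(z)-\tau(x)-a)^2]&\geq \frac{d(x,z)^2}{36\cdot 5^n}.\label{eq:var}
\end{align}
\end{lemma}
\begin{proof}
We take the family $\tau_{\theta_1},\ldots,\tau_{\theta_p}$ associated with a basis as in \eqref{sss:BL}, where $m$ is sufficiently large and divisible. Let $x$ and $z$ be distinct points of $T$, and set $e=\beta(x,z)-d(x,z)/3$. We will show that at least $5^{-n}p$ members of the family satisfy $\tau(z)-\tau(x)\geq e$.

Choose $\tau_0\in\cT$, independently of $m$, such that $\tau_0(z)-\tau_0(x)>\beta(x,z)-d(x,z)/9$. We represent it by a section $s\in A_{3m/4}$ and set $V=s\cdot A_{m/4}$. Every non-zero $f$ in $V$ satisfies
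$$\tau_f(z)-\tau_f(x)>\frac34\Big(\beta(x,z)-\frac{d(x,z)}{9}\Big)+\frac14\big(\beta(x,z)-d(x,z)\big)=e.$$
Let $W$ be the span of the basis elements $\theta_i$ with $\tau_{\theta_i}(z)-\tau_{\theta_i}(x)<e$. For a non-zero element $f=\sum a_i\theta_i$ of $W$, valuative independence gives
$$\tau_f(z)=\max_{a_i\neq0}\tau_{a_i\theta_i}(z)<\max_{a_i\neq0}\tau_{a_i\theta_i}(x)+e=\tau_f(x)+e.$$
So $V\cap W=0$, and the codimension of $W$ in $A_m$ is at least $\dim A_{m/4}$. This exceeds $5^{-n}p$ when $m$ is large, as desired. Since $T$ is finite, one value of $m$ works for all pairs.

Applying this to both $(x,z)$ and $(z,x)$, we see that the upper third and the lower third of the interval $I(x,z)$ each contain a proportion at least $5^{-n}$ of the increments $\tau(z)-\tau(x)$. The lower third is at distance $2d(x,z)/3$ from $\beta(x,z)$, which implies \eqref{eq:mean}. One of these two thirds is at distance at least $d(x,z)/6$ from $a$, which implies \eqref{eq:var}.
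\end{proof}

\begin{prop}\label{prop-cover}
Let $\gamma$ be a rational number with $0<\gamma<1$. If $z_1,\ldots,z_q$ are points of a ball $B(x,r)$ such that $d(z_i,z_j)\geq\gamma r$ for all $i\neq j$, then
$$q\leq(100\cdot5^n/\gamma)^n.$$
\end{prop}
\begin{proof}
We apply Lemma \ref{lemm:spread} to $T=\{x,z_1,\ldots,z_q\}$, and we view
$$f_i=\tau(z_i)-\tau(x)-\E[\tau(z_i)-\tau(x)]$$
as a function on the resulting family. It has average zero, and $|f_i|\leq d(x,z_i)<r$. Thus
$$\psi_i=\E[(1+f_i/r)\,\tau]$$
is a convex combination of the members of the family. We set
$$\Phi(z_j)=\E[\tau(z_j)]+\frac{\E[f_j^2]}{2r}.$$
Since $\E[f_i]=0$, we have $\E[f_i\tau(z_j)]=\E[f_if_j]+\E[f_i\tau(x)]$, and the last term does not depend on $j$. For $i\neq j$, it follows from this and from \eqref{eq:var} that
$$(\psi_i-\Phi)(z_i)-(\psi_i-\Phi)(z_j)=\frac{\E[(f_i-f_j)^2]}{2r}\geq\frac{d(z_i,z_j)^2}{72\cdot5^n r}>\frac{\gamma}{100\cdot5^n}\,d(z_i,z_j).$$
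The strict inequality between the outer terms is preserved when we approximate the $\psi_i$ by convex combinations with rational coefficients. These belong to $\cT$, so that we can apply Lemma \ref{lemm:pack}.
\end{proof}

\subsection{Critical scales}
\sss \label{sss:delta} We fix the constants
$$\alpha=\frac{1}{2\cdot5^n},\qquad M=\frac{100}{\alpha},\qquad Q=\Big(\frac{8}{\alpha}\Big)^n.$$
Take an increasing sequence of finite subsets of $S$ whose union is dense. For each of them, Lemma \ref{lemm:spread} provides an average $\E[\tau]$, which is an element of $\cT$. By \eqref{sss:equi} and the Arzel\`a-Ascoli theorem, after adding rational constants, a subsequence of these averages converges uniformly to a function $b$ on $S$. We fix $b$ once and for all. For every $x\in S$ we define
$$\delta_x:S\to\R:z\mapsto\beta(x,z)-b(z)+b(x).$$
The increment $b(z)-b(x)$ lies in $I(x,z)$. Together with \eqref{eq:mean} and continuity, this shows that
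\begin{equation}\label{eq:comp}
\alpha\, d(x,z)\leq\delta_x(z)\leq d(x,z)
\end{equation}
for all $x$ and $z$ in $S$. This is similar to the comparison between the expected and the maximal vanishing order of a valuation in \cite{BlJo}. The advantage of $\delta_x$ over $d(x,\cdot)$ is that
$$b+\delta_x=b(x)+\sup_{\tau\in\cT}\,(\tau-\tau(x))$$
is a uniform limit of Fubini-Study functions, again by \eqref{sss:equi}.

\sss \label{sss:crit} Let $x$ be a point of $S$. We say that a positive rational number $h$ is a {\em critical scale} for $x$ if there exist a point $z\in S$ and a function $\tau\in\cT$ such that
$$\delta_x(z)\geq\frac{h}{M},\qquad(\tau-b)(z)\geq\frac34\,\delta_x(z),\qquad\tau-b\leq\min\Big\{\delta_x,\,h+\frac14\delta_x\Big\}\ \mbox{ on }S.$$
In other words, some section grows at a rate close to the maximal one up to a distance comparable to $h$, but much more slowly at larger distances. The next two propositions say that there are few critical scales, and that no homology is created at the other ones.

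\begin{prop}\label{prop-crit}
Let $h_1,\ldots,h_q$ be critical scales for a point $x$ of $S$ such that $h_{i+1}\geq16Mh_i$ for all $i<q$. Then $q\leq Q$.
\end{prop}
\begin{proof}
For each $h_i$ we choose $z_i$ and $\tau_i$ as in \eqref{sss:crit}, and we set $e_i=\delta_x(z_i)$. From $3e_i/4\leq h_i+e_i/4$ we get $h_i/M\leq e_i\leq2h_i$. Let $i<j$. Then $h_i\leq e_j/16$ and $e_i\leq e_j/8$; in particular, $z_i\neq z_j$. By \eqref{eq:comp},
$$\frac{\alpha}{8}\,d(z_i,z_j)\leq\frac{e_i+e_j}{8}\leq\frac{9}{64}\,e_j<\frac{3}{16}\,e_j.$$
Now we set $\Phi=b+\delta_x/2$. The inequalities in \eqref{sss:crit} give
\begin{align*}
(\tau_i-\Phi)(z_i)&\geq0,&(\tau_i-\Phi)(z_j)&\leq h_i-\frac{e_j}{4}\leq-\frac{3}{16}\,e_j,\\
(\tau_j-\Phi)(z_j)&\geq\frac{e_j}{4},&(\tau_j-\Phi)(z_i)&\leq\frac{e_i}{2}\leq\frac{1}{16}\,e_j.
\end{align*}
In both lines, the first value exceeds the second by at least $3e_j/16$. So Lemma \ref{lemm:pack} applies with $\lambda=\alpha/8$.
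\end{proof}

\begin{prop}\label{prop-compress}
Let $x$ be a point of $S$ and let $h$ be a positive rational number that is not a critical scale for $x$. Then there exist subsets $P\subset U$ of $S$ such that the inclusion $P\to U$ is a homotopy equivalence and
$$P\subset B(x,h/100),\qquad B(x,h/2)\subset U\subset B(x,9h/\alpha).$$
\end{prop}
\begin{proof}
We write $\delta=\delta_x$ and $\eta=h/(8M)$. By \eqref{sss:delta}, we can choose $\tau_0\in\cT$ and a Fubini-Study function $\varphi$ such that
$$|\tau_0-b|<\eta,\qquad|\varphi-(b+\delta)|<\eta$$
on $S$. Then $\delta'=\varphi-\tau_0$ satisfies $|\delta'-\delta|<2\eta$. We consider the Fubini-Study functions
$$\xi=\frac34\tau_0+\frac14\varphi-h=\tau_0+\frac14\delta'-h,\qquad\psi=\max\{\tau_0+h,\,\xi\}.$$
Let $u$, $P$ and $U$ be obtained by applying Proposition \ref{prop-env} to $\varphi$ and $\psi$. We check the three inclusions.

If $d(x,z)<h/2$, then $\delta'(z)<h$ by \eqref{eq:comp}. Thus $\varphi(z)<\tau_0(z)+h\leq\psi(z)$, and $z$ lies in $U$ by Proposition \ref{prop-env}\eqref{it:in}.

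We have $\xi\leq\psi$ and $\varphi-\xi=3\delta'/4+h>0$ on $S$. So if $z$ lies in $U$, then $\xi(z)<\psi(z)$ by Proposition \ref{prop-env}\eqref{it:out}. This means that $\delta'(z)<8h$. Hence $\delta(z)<9h$ and $d(x,z)<9h/\alpha$.

Finally, let $z$ be a point of $P$. By Proposition \ref{prop-env}\eqref{it:contact}, there is a function $\tau'\in\cT$ such that $\tau'\leq\min\{\varphi,\psi\}$ on $S$ and $\tau'(z)=\varphi(z)$. Set $\tau=\tau'-\eta$. Then
$$\tau-b\leq\min\Big\{\delta,\,\max\Big\{h,\frac14\delta-h\Big\}\Big\}\leq\min\Big\{\delta,\,h+\frac14\delta\Big\}$$
on $S$, and $(\tau-b)(z)\geq\delta(z)-2\eta$. If we had $\delta(z)\geq h/M=8\eta$, then $(\tau-b)(z)$ would be at least $3\delta(z)/4$, and $h$ would be a critical scale for $x$. Therefore $\delta(z)<h/M$, and $d(x,z)<h/(M\alpha)=h/100$.
\end{proof}

\section{The homology of the essential skeleton}\label{sec:homology}

\subsection{The Betti numbers are bounded}\label{ss:bound}
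\sss We now deduce our bound from Propositions \ref{prop-cover}, \ref{prop-crit} and \ref{prop-compress}. The argument in this subsection is the one of Gromov \cite{Gromov}; see also \cite{Cheeger}. We give it in full, since our notion of criticality is different from his.

We fix a field $\F$ and a local system $\cF$ of $\F$-vector spaces of finite rank on $S$. All homology groups in this subsection have coefficients in $\cF$. Since $S$ is a polyhedron of dimension at most $n$, its open subsets have no homology in degrees larger than $n$.

\begin{lemma}\label{lemm:MV}
For $1\leq i\leq N$, let $U_i^0\subset U_i^1\subset\cdots\subset U_i^{n+1}$ be open subsets of $S$. Set $U^j=\bigcup_iU_i^j$, and $U_J^j=\bigcap_{i\in J}U_i^j$ for every non-empty subset $J$ of $\{1,\ldots,N\}$. Then
$$\rk\big(H_*(U^0)\to H_*(U^{n+1})\big)\leq\sum_{j=0}^n\ \sum_{1\leq|J|\leq n+1}\rk\big(H_j(U_J^j)\to H_j(U_J^{j+1})\big).$$
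\end{lemma}
\begin{proof}
Fix a degree $l\leq n$. The Mayer-Vietoris spectral sequence of the cover of $U^j$ by the sets $U_i^j$ defines a filtration
$$0=F^j_{-1}\subset F^j_0\subset\cdots\subset F^j_l=H_l(U^j)$$
such that $F^j_p/F^j_{p-1}$ is a subquotient of $\bigoplus_{|J|=p+1}H_{l-p}(U_J^j)$, compatibly with the maps from level $j$ to level $j+1$. So for $0\leq j\leq l$, the rank of
$$F^j_{l-j}/F^j_{l-j-1}\to F^{j+1}_{l-j}/F^{j+1}_{l-j-1}$$
is at most
$$\rho_j=\sum_{|J|=l-j+1}\rk\big(H_j(U_J^j)\to H_j(U_J^{j+1})\big).$$
Let $W_j$ be the inverse image of $F^j_{l-j}$ in $H_l(U^0)$. The kernel of the map from $W_j$ to $F^{j+1}_{l-j}/F^{j+1}_{l-j-1}$ is contained in $W_{j+1}$, so that $\mathrm{codim}\,W_{j+1}\leq\mathrm{codim}\,W_j+\rho_j$. We have $W_0=H_l(U^0)$, and $W_{l+1}$ is the kernel of $H_l(U^0)\to H_l(U^{l+1})$. Thus the rank of this last map is at most $\rho_0+\cdots+\rho_l$. Now take the sum over $l$.
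\end{proof}

\begin{theorem}\label{thm-curve}
There is a constant $c(n)$, depending only on $n$, such that for every family $X$ as in \eqref{sss:setup}, every field $\F$ and every local system $\cF$ of $\F$-vector spaces of finite rank on $\Sk(X_K)$, we have
$$\dim_{\F}H_*(\Sk(X_K),\cF)\leq c(n)\rk\cF.$$
\end{theorem}
\begin{proof}
We set
$$\gamma=\frac{1}{16M(M+2)^{n+1}},\qquad N_0=(100\cdot5^n/\gamma)^n,\qquad A=(n+1)(N_0+1)^{n+1},$$
and we will prove the theorem with $c(n)=A^Q$.

We consider pairs $(x,r)$ where $x$ is a point of $S$ and $r$ is a positive rational number. The {\em content} of such a pair is
$$\ct(x,r)=\rk\big(H_*(B(x,r))\to H_*(B(x,Mr))\big).$$
We say that $(x,r)$ is {\em incompressible} if $10r$ is a critical scale for every point of $B(x,4r)$. We say that $(x,r)$ has {\em depth at least $q$} if there exist rational numbers $h_1,\ldots,h_q$, with
$$h_1\geq160Mr,\qquad h_{i+1}\geq16Mh_i,$$
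that are critical scales for every point of $B(x,5r)$. Every pair has depth at least $0$, and by Proposition \ref{prop-crit}, no pair has depth at least $Q+1$. We will show by descending induction on $q\in\{0,\ldots,Q\}$ that
\begin{equation}\label{eq:ind}
\ct(x,r)\leq A^{Q-q}\rk\cF
\end{equation}
for every pair $(x,r)$ of depth at least $q$. The theorem follows by taking $q=0$ and $r$ larger than the diameter of $S$.

Let $(x,r)$ have depth at least $q$, and assume first that it is incompressible. We set $r_j=(M+2)^j\gamma r$ for $0\leq j\leq n+1$, so that $r_j\leq r/(16M)$. Choose a maximal subset $\{x_1,\ldots,x_N\}$ of $B(x,r)$ whose points are at mutual distance at least $r_0$. By Proposition \ref{prop-cover}, we have $1\leq N\leq N_0$. Each pair $(x_i,r_j)$ has depth at least $q+1$. Indeed, $B(x_i,5r_j)$ is contained in $B(x,4r)$, and we can put $10r$ in front of the sequence $h_1,\ldots,h_q$. In particular $q<Q$, and the induction hypothesis applies to these pairs.

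We use Lemma \ref{lemm:MV} for the balls $U_i^j=B(x_i,r_j)$. We have $B(x,r)\subset U^0$ and $U^{n+1}\subset B(x,Mr)$. If $j\leq n$ and $U_J^j$ is non-empty, then the points $x_i$ with $i\in J$ are at mutual distance less than $2r_j$. Thus, for any $i\in J$,
$$U_J^j\subset B(x_i,r_j)\subset B(x_i,Mr_j)\subset U_J^{j+1}.$$
So each term in Lemma \ref{lemm:MV} is zero or bounded by some $\ct(x_i,r_j)$, which is at most $A^{Q-q-1}\rk\cF$. There are at most $A$ terms, and \eqref{eq:ind} follows.

Now assume that $(x,r)$ is not incompressible. Choose $x'\in B(x,4r)$ for which $10r$ is not a critical scale, and set $r'=r/10$. Proposition \ref{prop-compress} provides a homotopy equivalence $P\subset U$ with $P\subset B(x',r')$ and
$$B(x,r)\subset B(x',5r)\subset U\subset B(x',9Mr/10)\subset B(x,Mr).$$
Hence the image of $H_*(B(x,r))$ in $H_*(B(x,Mr))$ is contained in the image of $H_*(B(x',r'))$. Since $B(x',Mr')\subset B(x,Mr)$, we get $\ct(x,r)\leq\ct(x',r')$. Since $B(x',5r')\subset B(x,5r)$, the pair $(x',r')$ still has depth at least $q$.

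We repeat this operation as long as possible. If we reach an incompressible pair, then \eqref{eq:ind} follows from the previous case. Otherwise, we obtain a sequence of balls whose radii tend to zero and whose centers converge to a point $y$ of $B(x,5r)$. The image in $H_*(B(x,Mr))$ of the homology of each of these balls contains the image of $H_*(B(x,r))$. But $y$ has a contractible neighbourhood inside $B(x,Mr)$, because $S$ is a polyhedron, and this neighbourhood contains one of the balls. Thus $\ct(x,r)\leq\rk\cF$, and \eqref{eq:ind} holds in this case, too.
\end{proof}

\sss The constant is effective. We have $\ln A=O(n^4)$ and $\ln Q=O(n^2)$, so that $c(n)\leq\exp(\exp(an^2))$ for an absolute constant $a$. We have made no attempt to optimize it.

\subsection{Varieties over the field of Laurent series}
\sss From now on, $X$ denotes a Calabi-Yau variety over $K$, which need not be defined over an algebraic curve. Since our bound only involves a homotopy type, we can reduce to the previous case by the approximation method of \cite[5.1.2]{MuNi} and \cite[\S4.2]{NX}.

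\begin{theorem}\label{thm-main}
Let $X$ be a smooth, projective and geometrically connected $K$-variety of dimension $n\geq1$ whose canonical divisor is torsion. Let $T$ be one of the following spaces: the essential skeleton $\Sk(X)$, the analytification $X^{\an}$, or the dual complex of the special fiber of a projective $snc$-model of $X$ over $R$. Then for every field $\F$ and every local system $\cF$ of $\F$-vector spaces of finite rank on $T$, we have
$$\sum_{i\geq0}\dim_{\F}H_i(T,\cF)\leq c(n)\rk\cF.$$
\end{theorem}
\begin{proof}
Let $\cY$ be a projective $snc$-model of $X$ over $R$. Both the dual complex $\D((\cY_k)_{\red})$ and $\Sk(X)$ are strong deformation retracts of $X^{\an}$; see \cite[3.1.3, (3.1.4) and 4.2.4]{NX}, and \cite{KNX} for the case where the canonical divisor is only torsion. So it is enough to consider $T=\D((\cY_k)_{\red})$.

Choose $m>0$ such that $\omega_{X/K}^{\otimes m}$ is trivial. The scheme $\cY$ descends to a flat projective scheme over a finitely generated $k[t]$-subalgebra $R'$ of $R$. Enlarging $R'$, we can assume that over $R'[1/t]$ this scheme is smooth, with geometrically connected fibers of dimension $n$ and with trivial relative $m$-canonical sheaf. By Greenberg's approximation theorem, the inclusion $R'\to R$ is congruent modulo $t^2$ to a morphism of $k[t]$-algebras from $R'$ to the henselization of $k[t]$ at $(t)$. This morphism factors through the coordinate ring of an \'etale neighbourhood $(\cC,0)$ of the origin in the affine line. By base change, we obtain a flat projective $\cC$-scheme $\cY'$ that agrees with $\cY$ modulo $t^2$. After shrinking $\cC$, its restriction $X'$ to $\cC\setminus\{0\}$ is a family as in \eqref{sss:setup}, and $\cY'$ is an $snc$-model of $X'$ by \cite[4.2.2]{NX}. The special fibers of $\cY$ and $\cY'$ are isomorphic. Hence $T$ is homotopy equivalent to $(X'_K)^{\an}$, and thus to $\Sk(X'_K)$. Now we apply Theorem \ref{thm-curve}.
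\end{proof}

\begin{cor}\label{cor-cells}
Let $X$ be as in Theorem \ref{thm-main}.
\begin{enumerate}
\item The abelian group $H_*(X^{\an},\Z)$ can be generated by $c(n)$ elements.
\item If $X^{\an}$ is simply connected, then it is homotopy equivalent to a CW complex with at most $2(n+1)c(n)$ cells.
\end{enumerate}
\end{cor}
\begin{proof}
The group $H=H_*(X^{\an},\Z)$ is finitely generated, so its minimal number of generators is the maximum of $\dim_{\F_p}H/pH$ over all primes $p$. By the universal coefficient theorem, $H/pH$ embeds in $H_*(X^{\an},\F_p)$. This proves the first assertion. A simply connected CW complex is homotopy equivalent to one that has one cell for each infinite cyclic summand of its homology groups and two cells for each finite cyclic summand \cite[4C.1]{Hatcher}. This proves the second.
\end{proof}

\sss \label{sss:Wu} To see that Theorem \ref{thm-main} is not a formal consequence of the results in \cite{NX}, consider the connected sum $W_q$ of $q$ copies of the Wu manifold $SU(3)/SO(3)$. It is a simply connected closed $5$-manifold with the rational homology of a sphere, and $H_2(W_q,\Z)=(\Z/2\Z)^q$. By Corollary \ref{cor-cells}, as soon as $q>c(5)$, no Calabi-Yau fivefold over $K$ has an essential skeleton that is homotopy equivalent to $W_q$. For the degenerations considered in their conjecture, Kontsevich and Soibelman predict that this is already impossible for $q=1$. Our method does not reach this case: it makes no use of simple connectedness, and without that assumption the homology of the skeleton can have torsion.

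\begin{thebibliography}{BCHM10}

\bibitem[Be09]{berk-limit}
V.~G. Berkovich.
A non-Archimedean interpretation of the weight zero subspaces of limit mixed Hodge structures.
In: {\em Algebra, arithmetic, and geometry, Vol. I}, Progr. Math. 269, Birkh\"auser, 2009.

\bibitem[BCHM10]{BCHM}
C.~Birkar, P.~Cascini, C.~D. Hacon and J.~McKernan.
Existence of minimal models for varieties of log general type.
{\em J. Amer. Math. Soc.} 23 (2010), 405--468.

\bibitem[BlJ20]{BlJo}
H.~Blum and M.~Jonsson.
Thresholds, valuations, and K-stability.
{\em Adv. Math.} 365 (2020), 107062.

\bibitem[BL26]{BL}
H.~Blum and Y.~Liu.
Valuative independence for Calabi--Yau varieties.
Preprint, arXiv:2604.27890.

\bibitem[BFJ16]{BFJ}
S.~Boucksom, C.~Favre and M.~Jonsson.
Singular semipositive metrics in non-Archimedean geometry.
{\em J. Algebraic Geom.} 25 (2016), 77--139.

\bibitem[BoJ22]{BoJo}
S.~Boucksom and M.~Jonsson.
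Global pluripotential theory over a trivially valued field.
{\em Ann. Fac. Sci. Toulouse Math.} 31 (2022), 647--836.

\bibitem[Ch91]{Cheeger}
J.~Cheeger.
Critical points of distance functions and applications to geometry.
In: {\em Geometric topology: recent developments}, Lecture Notes in Math. 1504, Springer, 1991.

\bibitem[DG62]{DG}
L.~Danzer and B.~Gr\"unbaum.
\"Uber zwei Probleme bez\"uglich konvexer K\"orper von P.~Erd\H{o}s und von V.~L. Klee.
{\em Math. Z.} 79 (1962), 95--99.

\bibitem[dFKX17]{dFKX}
T.~de Fernex, J.~Koll\'ar and C.~Xu.
The dual complex of singularities.
In: {\em Higher dimensional algebraic geometry}, Adv. Stud. Pure Math. 74, Math. Soc. Japan, 2017. arXiv:1212.1675.

\bibitem[Gr81]{Gromov}
M.~Gromov.
Curvature, diameter and Betti numbers.
{\em Comment. Math. Helv.} 56 (1981), 179--195.

\bibitem[GS77]{GrSh}
K.~Grove and K.~Shiohama.
A generalized sphere theorem.
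{\em Ann. of Math.} 106 (1977), 201--211.

\bibitem[Ha02]{Hatcher}
A.~Hatcher.
{\em Algebraic topology.}
Cambridge University Press, 2002.

\bibitem[Ko13]{Kol13}
J.~Koll\'ar.
{\em Singularities of the minimal model program.}
Cambridge Tracts in Math. 200, Cambridge University Press, 2013.

\bibitem[KM98]{KM}
J.~Koll\'ar and S.~Mori.
{\em Birational geometry of algebraic varieties.}
Cambridge Tracts in Math. 134, Cambridge University Press, 1998.

\bibitem[KNX18]{KNX}
J.~Koll\'ar, J.~Nicaise and C.~Xu.
Semi-stable extensions over 1-dimensional bases.
{\em Acta Math. Sin. (Engl. Ser.)} 34 (2018), 103--113.

\bibitem[KX16]{KX}
J.~Koll\'ar and C.~Xu.
The dual complex of Calabi--Yau pairs.
{\em Invent. Math.} 205 (2016), 527--557.

\bibitem[KS06]{KoSo}
M.~Kontsevich and Y.~Soibelman.
Affine structures and non-Archimedean analytic spaces.
In: {\em The unity of mathematics}, Progr. Math. 244, Birkh\"auser, 2006.

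\bibitem[Li26]{Li}
Y.~Li.
Valuative independence and metric SYZ conjecture.
Preprint, arXiv:2605.00516.

\bibitem[MN15]{MuNi}
M.~Musta\c{t}\u{a} and J.~Nicaise.
Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton.
{\em Algebr. Geom.} 2 (2015), 365--404.

\bibitem[NX16]{NX}
J.~Nicaise and C.~Xu.
The essential skeleton of a degeneration of algebraic varieties.
{\em Amer. J. Math.} 138 (2016), 1645--1667.

\bibitem[Xu26]{KaiXu}
K.~Xu.
Picard ranks and Hodge numbers of Calabi--Yau varieties.
Preprint, arXiv:2611.30618.

\end{thebibliography}

\end{document}
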